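\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*),itemsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\up}{\mathord{\uparrow}}
\newcommand{\dn}{\mathord{\downarrow}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
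\DeclareMathOperator{\Ub}{Ub}
\DeclareMathOperator{\Lb}{Lb}
\DeclareMathOperator{\cf}{cf}

\title{\textsc{Four obstructions to the Aharoni--Korman conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{spine} of a poset is a chain which meets every part of some partition of the poset into antichains. Aharoni and Korman conjectured that every poset without an infinite antichain has a spine. Hollom disproved this, and proved it for countable posets satisfying a condition called vacillation.

We prove that a counterexample, of any cardinality, must contain one of four explicit countable posets: a decreasing linear sum of infinitely many half-grids, the same sum of copies of Rado's poset, or the reverse of one of these. None of the four can be omitted. It follows that every poset of finite width has a spine, which was open even for countable posets of width three. For countable posets we prove a sharper statement, which contains Hollom's theorem.

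We also answer two further questions of Hollom. There are vacillating counterexamples of every uncountable cardinality, and there is a countable vacillating poset for which the $k$-chain form of the conjecture fails for every $k\geq2$.
\end{abstract}

\tableofcontents

\section{Introduction}

The dual form of Dilworth's theorem \cite{Mirsky} says that a finite poset can be partitioned into antichains in such a way that a single chain meets all of them. In any poset, a chain for which such a partition exists is called a \emph{spine}. The disjoint union of finite chains of unbounded length has no spine, so an infinite version of the theorem needs a hypothesis. Aharoni and Korman proposed the \emph{finite antichain condition} (FAC), which asks that all antichains be finite.

\begin{conjecture}[\cite{AK}]\label{conj:ak}
Every FAC poset has a spine.
\end{conjecture}

Hollom \cite{HolFalse} found a countable counterexample. In this paper we identify a structure that every counterexample has to contain.

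Let $G$ and $R$ be the following two orders on $\{(i,a)\in\NN^2: i<a\}$:
\begin{align*}
(i,a)\leq_G(j,b)&\iff i\leq j\text{ and }a\leq b,\\
(i,a)\leq_R(j,b)&\iff (i=j\text{ and }a\leq b)\text{ or }a<j.
\end{align*}
Thus $G$ is the \emph{half-grid} and $R$ is \emph{Rado's poset} \cite{Rado}. For a poset $W$, let $\Sigma W$ be the linear sum of an infinite decreasing sequence $W_0>W_1>\cdots$ of copies of $W$. We write $P^*$ for the reverse of $P$, and all copies are induced. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $P$ be an FAC poset, of any cardinality, which has no spine.
\begin{enumerate}
\item One of $P$ and $P^*$ contains a copy of $\Sigma G$ or of $\Sigma R$.
\item If $P$ is countable, then one of $P$ and $P^*$ has a convex subset $Q$ which contains such a copy, and in which $\{y\in Q:y\geq x\}$ is well-founded for every $x\in Q$.
\end{enumerate}
\end{theorem}

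Both $G$ and $R$ have arbitrarily large finite antichains, so part (i) has the following consequence.

\begin{corollary}\label{cor:width}
Every poset of finite width has a spine. More generally, so does every FAC poset in which each interval $[x,y]$ has finite width.
\end{corollary}

\subsection{Known results}

Aharoni and Korman \cite{AK} proved Conjecture~\ref{conj:ak} for posets of width two. Duffus and Goddard \cite{DG} proved it for products of a chain with a finite poset, and for posets with no infinite interval. Zaguia \cite{Zaguia} proved it for $N$-free posets, and also obtained the next result, which is the only earlier case of the conjecture that we use.

\begin{theorem}[{\cite[Theorem 6]{Zaguia}}]\label{thm:zaguia}
A poset in which each element is incomparable with only finitely many others has a spine.
\end{theorem}

The counterexample of \cite{HolFalse} has infinite width. Hollom asked there whether finite width guarantees a spine \cite[Question 3.1]{HolFalse}, and noted that even countable posets of width three were unresolved. Lupini \cite{Lupini} has since extended the construction to a countable FAC poset without a strongly maximal chain, which is a weaker object than a spine.

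The work closest to ours is \cite{HolStruct}. A chain $C$ is \emph{saturated} if no further element lying between two elements of $C$ is comparable with all of $C$. A poset is \emph{vacillating} if it has no saturated chain $C$ such that $C$ or $C^*$ is a linear sum $C_0<C_1<\cdots$ of infinite co-well-founded chains.

\begin{theorem}[{\cite[Theorem 1.3]{HolStruct}}]\label{thm:hollom}
Every countable vacillating FAC poset has a spine.
\end{theorem}

Lists of unavoidable subposets occur elsewhere in the theory of FAC posets. For example, Abraham and Pouzet \cite{AP} use uncountable half-grids to describe when many chains are needed to cover an FAC poset.

\subsection{Our contributions}

Part (ii) of Theorem~\ref{thm:main} implies Theorem~\ref{thm:hollom}. To see this, let $W_0>W_1>\cdots$ be the summands of the copy in $Q$, and choose in each $W_n$ a chain of type $\omega$, with least element $y_n$. Extend the union of these chains to a maximal chain $C$ of $Q$. Each set $C\cap[y_{n+1},y_n)$ is infinite and well-ordered, and their union is saturated because $Q$ is convex. Hence $P$ is not vacillating.

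Theorem~\ref{thm:main} goes further in two ways: it covers many non-vacillating posets, and part (i) needs no bound on the cardinality. In particular, Corollary~\ref{cor:width} answers \cite[Question 3.1]{HolFalse} in full. We also show that the list of obstructions cannot be shortened.

\begin{theorem}\label{thm:sharp}
For each of $\Sigma G$, $\Sigma R$, $(\Sigma G)^*$ and $(\Sigma R)^*$, there is a countable FAC poset without a spine which contains none of the other three.
\end{theorem}

Hollom asked whether Theorem~\ref{thm:hollom} itself extends to uncountable posets, and whether it extends to the form of the conjecture with $k$ chains \cite[Questions 9.3 and 9.4]{HolStruct}. Both answers are negative.

\begin{theorem}\label{thm:uncountable-example}
For every uncountable cardinal $\kappa$ there is a vacillating FAC poset of cardinality $\kappa$ without a spine.
\end{theorem}

\begin{theorem}\label{thm:k-example}
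There is a countable vacillating FAC poset in which, for every $k\geq2$, it is impossible to find disjoint chains $C_1,\dots,C_k$ and a partition into antichains such that each part $A$ meets $\min(|A|,k)$ of the chains.
\end{theorem}

By Theorem~\ref{thm:uncountable-example} and the deduction above, countability cannot be removed from part (ii) of Theorem~\ref{thm:main}.

\subsection{Proof outline and motivation}

We use several ideas from \cite{HolStruct}: maximal tubes and their use in building spines, separating tubes, quasifoundedness, and the device of passing to the elements incomparable with a suitably maximal antichain. We need them with ``finite'' replaced by ``of size less than $\kappa$''. Lemmas~\ref{lem:absorb}--\ref{lem:qf} are the resulting analogues of results in \cite{HolStruct}, and we prove them in full.

The first new step, in Section~\ref{sec:finding}, treats the configuration that vacillation excludes. This is a poset which is well-founded above each of its points, but which contains an infinite decreasing sequence of increasing chains. From any starting point one can build a tube greedily upwards, but there is no lowest starting point. We record the state of the greedy process when it passes a given height; this state is an ideal. Infinitely many possible states at one height force a copy of $G$ or $R$. If $\Sigma G$ and $\Sigma R$ are absent, there are therefore only finitely many states at all sufficiently low heights, and K\"onig's lemma gives a run of the process with no starting point. This settles the countable case.

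The second new step, in Section~\ref{sec:uncountable}, is an induction on the cardinality $\kappa$. For regular $\kappa$, a tube is a linear sum of smaller posets. For singular $\kappa$ it need not be, and we carry a second statement through the induction which allows us to cut spines. Countable cofinality is the hardest case, and needs another application of K\"onig's lemma.

Section~\ref{sec:examples} contains the examples, all of which are variations on the construction in \cite{HolFalse}. Open problems are in Section~\ref{sec:conclusion}.

\section{Preliminaries}

We work in ZFC. For $x$ in a poset, put $\up x=\{y:y\geq x\}$ and $\dn x=\{y:y\leq x\}$. Let $N(x)$ be the set of elements incomparable with $x$, which we call its \emph{neighbours}. For a set $X$, we write $\dn X$ and $\up X$ for the down-set and up-set it generates, and $\Ub(X)$ and $\Lb(X)$ for its sets of upper and lower bounds. The \emph{hull} of $X$ is $\up X\cap\dn X$, and $X$ is \emph{convex} if it equals its hull. The notation $X<Y$ means that $x<y$ for all $x\in X$ and $y\in Y$.

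An \emph{ideal} is a non-empty down-set in which any two elements have a common upper bound, and a \emph{filter} is the dual notion. A \emph{component} of a poset is a connected component of the graph joining each element to its neighbours. The empty poset has the empty spine. If each summand of a linear sum has a spine, then the union of these is a spine of the sum.

\begin{fact}\label{fact:path}
A poset $P$ is the linear sum of its components. If $x=v_0,v_1,\dots,v_m=y$ is a sequence in which consecutive terms are neighbours, then
\[
P\setminus(\dn x\cup\up y)\subseteq\bigcup_{i\leq m}\bigl(\{v_i\}\cup N(v_i)\bigr).
\]
\end{fact}

Both statements are standard. They hold because no element lies between two neighbours, so an element outside the right-hand side is either above every $v_i$ or below every $v_i$.

\begin{fact}\label{fact:size}
An infinite FAC poset $P$ contains a chain of cardinality $|P|$. If $\nu$ is an infinite cardinal and $|\dn x|<\nu$ for all $x\in P$, then $|P|\leq\nu$.
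\end{fact}

The first statement is the Erd\H{o}s--Dushnik--Miller theorem $\kappa\to(\kappa,\omega)^2$ \cite{DM}. For the second, a subset of size $\nu$ of a chain in $P$ has no upper bound, so it is cofinal in that chain. The chain therefore has size at most $\nu\cdot\nu$.

We need two lemmas about ideals. Both use the following remark: if an ideal is contained in none of finitely many down-sets, then it has an element outside all of them, and this element can be taken above any given finite subset of the ideal.

\begin{lemma}\label{lem:descending}
Let $I_0\supsetneq I_1\supsetneq\cdots$ be ideals of an FAC poset. After passing to a subsequence, there are $x_n\in I_n$ such that $x_m\in\Ub(I_n)$ whenever $m<n$.
\end{lemma}

\begin{proof}
Choose $x_n\in I_n\setminus I_{n+1}$ recursively so that, for each $m<n$, we have $x_n\leq x_m$ only if $I_n\subseteq\dn x_m$. For $m<n$ we have $x_m\notin I_n$, so $x_m\not\leq x_n$. There is no infinite antichain, so Ramsey's theorem gives a decreasing subsequence of $(x_n)$, and this is as required.
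\end{proof}

Call a family $\cJ$ of ideals \emph{undominated} if no element of $\bigcup\cJ$ is an upper bound of a member of $\cJ$. The last case of the next proof is essentially Rado's argument \cite{Rado}.

\begin{lemma}\label{lem:grid}
If $\cJ$ is an infinite undominated family of ideals in an FAC poset, then $\bigcup\cJ$ contains an element $p$ and a copy of $G$ or $R$ lying above $p$.
\end{lemma}

\begin{proof}
Each of $G$ and $R$ contains a copy of itself above $(0,1)$, so it is enough to find a copy. By Ramsey's theorem, $\cJ$ contains distinct ideals $I_0,I_1,\dots$ which are decreasing, increasing or pairwise incomparable under inclusion. Lemma~\ref{lem:descending} excludes the first case. In the other two we choose elements $x_{i,a}\in I_i$ for $i<a$, in order of increasing $a$ and, for fixed $a$, of increasing $i$.

Suppose that the ideals increase. Choose $x_{i,a}$ outside $I_j$ for all $j<i$, outside $\dn y$ for every previously chosen $y$, and above every previously chosen $x_{j,b}$ with $j\leq i$. Then $x_{i,a}\leq x_{j,b}$ if and only if $i\leq j$ and $a\leq b$, so we have a copy of $G$.

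Suppose that the ideals are pairwise incomparable. None has a greatest element, so we may choose $x_{i,a}$ strictly above all earlier $x_{i,b}$, and outside $I_j$ for all $j\leq a$ with $j\neq i$. For $i\neq j$, the relation $x_{i,a}\leq x_{j,b}$ then requires $a<j$. Colour each quadruple $i<a<j<b$ according to whether this relation holds, and restrict all indices to an infinite homogeneous set. If the relation never holds, we obtain an infinite antichain. So it always holds, and we have a copy of $R$.
\end{proof}

\section{Maximal tubes at an arbitrary cardinal}\label{sec:tubes}

In this section and the next, $\kappa$ is a fixed infinite cardinal and all posets are FAC. A set is \emph{small} if its size is less than $\kappa$, and \emph{large} otherwise. We do not assume that $\kappa$ is regular.

\begin{definition}
A set $T\subseteq P$ is a \emph{$\kappa$-tube}, or simply a \emph{tube}, if $N(t)\cap T$ is small for every $t\in T$. It is \emph{maximal} if $N(x)\cap T$ is large for every $x\in P\setminus T$. It is \emph{separating} if it is non-empty and $N(x)\cap T$ is empty or large for every $x\in P\setminus T$.
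\end{definition}

In a linear sum, the union of maximal tubes of the summands is a maximal tube.

A non-empty chain $X$ is \emph{rising} if $X\cap\up x$ is large for every $x\in X$, \emph{falling} if $X^*$ is rising, and \emph{open} if it is both rising and falling. For $\kappa=\omega$, a falling chain is just a non-empty chain with no least element. A \emph{rising ideal} is the down-set generated by a rising chain, and a \emph{falling filter} is defined dually.

Every large poset contains a rising or a falling chain. Indeed, it contains a large chain $X$ by Fact~\ref{fact:size}. The set of $x\in X$ with $X\cap\dn x$ small is rising if it is large, and otherwise its complement in $X$ is falling.

A poset $I$ is \emph{$\kappa$-like} if it is large and $I\setminus\up x$ is small for every $x\in I$. Such a poset is a tube, has no greatest element, and has size exactly $\kappa$ by Fact~\ref{fact:size}. Each of its large subsets is cofinal, so its proper down-sets are small and it has a cofinal rising chain.

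\begin{observation}\label{obs:like}
If $I$ is a $\kappa$-like down-set of $P$, then every $y\in P\setminus(I\cup\Ub(I))$ has $\kappa$ neighbours in $I$.
\end{observation}

Indeed, if $x\in I$ and $x\not\leq y$, then $I\cap\up x\subseteq N(y)$. The next lemma links tubes to spines.

\begin{lemma}\label{lem:absorb}
Let $T\subseteq P$ be a tube, and let $Y\subseteq P\setminus T$ satisfy $|Y|\leq\kappa$. If $N(y)\cap T$ is large for every $y\in Y$, then every spine of $T$ is a spine of $T\cup Y$.
\end{lemma}

\begin{proof}
Fix a partition of $T$ witnessing the spine, and let $y\in Y$. The parts are finite, so at least $\kappa$ of them meet $N(y)$. We show that fewer than $\kappa$ of these contain an element below $y$.

Fix one such part $A$, with $z,u\in A$ satisfying $z\in N(y)$ and $u<y$. Let $A'$ be another, with corresponding elements $z',u'$. Suppose that $A'$ misses $N(z)\cup N(u)$. Since $z'\not<y$ we get $u<z'$, and likewise $u'<z$. Now $z<z'$ would give $u'<z'$, and $z'<z$ would give $u<z$. Both are impossible, so $A'$ meets the small set $T\cap(N(z)\cup N(u))$. This proves the bound.

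The same bound holds for parts containing an element above $y$. Hence at least $\kappa$ parts are contained in $N(y)$. Well-order $Y$ in type at most $\kappa$, and add each $y$ in turn to such a part which has not yet been used.
\end{proof}

\begin{lemma}\label{lem:zorn}
If every non-empty convex subset of $P$, regarded as a poset, has a separating tube, then $P$ has a maximal tube.
\end{lemma}

\begin{proof}
Consider the separating tubes of $P$ together with the empty set. Say that $T'$ extends $T$ if $T\subseteq T'$ and no element of $T'\setminus T$ has a neighbour in $T$. The union of a chain in this order is an upper bound for it, so Zorn's lemma gives a member $T$ with no proper extension.

Suppose that some $x\notin T$ has no neighbour in $T$. Let $Q$ be the set of $y\notin T$ with $T\cap\dn x<y<T\cap\up x$. This is convex and contains $x$, so it has a separating tube $T'$. Any element outside $T\cup Q$ with no neighbour in $T$ is separated from $Q$ by an element of $T$, and so has no neighbour in $T'$. It follows that $T\cup T'$ is a separating tube properly extending $T$, a contradiction. Thus $T$ is a maximal tube.
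\end{proof}

\begin{lemma}\label{lem:open}
Let $Q$ be the hull of an open chain in $P$. Then every maximal tube $T$ of $Q$ is a separating tube of $P$.
\end{lemma}

\begin{proof}
Certainly $T\neq\varnothing$. Let $x\in P\setminus Q$ have a neighbour $t\in T$. By convexity and symmetry, we may assume that $x$ is above no element of $Q$. Then $Q\cap\dn t\subseteq N(x)$, so it suffices to show that $T\cap\dn t$ is large.

Suppose that it is small, so that $T\setminus\up t$ is small. Every $y\in Q\cap\dn t$ has $N(y)\cap T\subseteq T\setminus\up t$, and so lies in $T$ by maximality. But $Q\cap\dn t$ is large, a contradiction.
\end{proof}

Call a poset \emph{quasifounded} if it contains neither rising chains $X_0>X_1>\cdots$ nor falling chains $X_0<X_1<\cdots$. The union of such a sequence is an open chain, so a poset with no open chain is quasifounded.

A finite union of quasifounded subsets of a poset is quasifounded. To see this, let a rising chain be the union of non-empty sets $Y$ and $Y'$. Either $Y$ is rising, or $Y\cap\up y$ is small for some $y\in Y$, and then $Y'\cap\up y$ is rising. So whenever a rising chain is covered by finitely many sets, one of them contains a rising subchain. The same holds for falling chains, and the assertion follows by the pigeonhole principle.

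\begin{lemma}\label{lem:qf}
Every quasifounded poset has a maximal tube. Every large poset with no falling chain has a $\kappa$-like down-set.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zorn}, for the first statement it suffices to find a separating tube in a non-empty quasifounded poset $P$. If $P$ is small, take $P$ itself. Otherwise we may assume by symmetry that $P$ has a rising chain.

There is a minimal rising ideal $I$. If not, take rising chains $Y_n$ with $\dn Y_0\supsetneq\dn Y_1\supsetneq\cdots$ and apply Lemma~\ref{lem:descending}. The rising chains $Y_n\cap\up x_n$ then form a decreasing sequence, which is impossible.

For $x\in I$, the set $I\cap\up x$ is large, and by minimality $I\setminus\up x$ contains no rising chain. If $I$ has no falling chain, it follows that $I$ is $\kappa$-like. This proves the second statement, and in this case we put $T=I$. Otherwise, by the dual argument, let $T$ be a minimal falling filter of the poset $I$. In both cases, for $t\in T$ the set $N(t)\cap T$ contains no rising or falling chain. Hence $T$ is a tube.

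Let $x\notin T$ have a neighbour $t\in T$. If $x\notin I$, then $N(x)$ contains the large set $I\cap\up t\subseteq T$. If $x\in I$, then $T$ is a falling filter of $I$, and $N(x)$ contains the large set $T\cap\dn t$. So $T$ is separating.
\end{proof}

\section{Finding a maximal tube}\label{sec:finding}

The goal of this section is the following result.

\begin{proposition}\label{prop:tube}
Let $P$ be an FAC poset with no maximal $\kappa$-tube. Then $P$ or $P^*$ has a convex subset $Q$ which contains $\Sigma G$ or $\Sigma R$, and such that $Q\cap\up x$ contains no falling chain for any $x\in Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zorn} we may pass to a convex subset, and assume that $P$ is non-empty and has no separating tube. Lemma~\ref{lem:open} then shows that
\begin{equation}\label{eq:no-open}
\text{no hull of an open chain in $P$ has a maximal tube.}
\end{equation}

\medskip\noindent\textbf{Step 1: choosing $Q$.}
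By Lemma~\ref{lem:qf}, $P$ is not quasifounded. As $P$ is FAC, there is an antichain $A$, possibly empty, which is maximal subject to the convex set $P_0=\{x:A\subseteq N(x)\}$ not being quasifounded. Then $N(x)\cap P_0$ is quasifounded for each $x\in P_0$.

The set $P_0$ contains an open chain. If all components of $P_0$ were quasifounded, the hull of this chain would be a linear sum of quasifounded posets. It would then have a maximal tube, contrary to \eqref{eq:no-open}. So some component $K$ of $P_0$ is not quasifounded. After reversing the order if necessary, $K$ contains rising chains $X_0>X_1>\cdots$.

Let $Q$ be the hull of the open chain $\bigcup_{n\geq2}X_n$, and fix elements $x_n\in X_n$. Suppose that $x\in Q$ and that $Q\cap\up x$ contains a falling chain $F$. Then $F\cup X_1$ is an open chain in the interval $[x,x_0]$. By Fact~\ref{fact:path}, applied in $P_0$, this interval is a finite union of quasifounded sets. The hull of $F\cup X_1$ is therefore quasifounded, contradicting Lemma~\ref{lem:qf} and \eqref{eq:no-open}.

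It remains to show that $Q$ contains $\Sigma G$ or $\Sigma R$. We assume that it does not, and construct a maximal tube of $Q$, contradicting \eqref{eq:no-open}. From now on all notation refers to the poset $Q$.

\medskip\noindent\textbf{Step 2: there are finitely many states.}
For $n\geq2$, let $\cJ_n$ be the family of rising ideals $J\subseteq\dn x_n$ for which $\Ub(J)\cap\dn x_n$ is small. This family is undominated: if $J,J'\in\cJ_n$ and $y\in J'\cap\Ub(J)$, then the large set $J'\cap\up y$ lies in $\Ub(J)\cap\dn x_n$.

Every element of $Q$ is above some $x_m$. So if $\cJ_n$ is infinite, Lemma~\ref{lem:grid} gives a copy of $G$ or $R$ inside $[x_m,x_n]$ for some $m>n$. If this happened for infinitely many $n$, we would obtain $\Sigma G$ or $\Sigma R$. Hence there is $n_0\geq2$ such that $\cJ_n$ is finite for all $n\geq n_0$.

\medskip\noindent\textbf{Step 3: passing from one state to the next.}

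\begin{claim}\label{claim:greedy}
For every rising ideal $J\subseteq\dn x_{n+1}$ there is $J'\in\cJ_n$ such that $\Ub(J')\subseteq\Ub(J)$, and $\Ub(J)\setminus\Ub(J')$ has a maximal tube $T$ with $T<\Ub(J')$.
\end{claim}

\begin{proof}
We define a decreasing transfinite sequence of up-sets, starting from $U_0=\Ub(J)$. By Step 1, $U_0$ contains no falling chain. While $U_\alpha\cap\dn x_n$ is large, use Lemma~\ref{lem:qf} to choose a $\kappa$-like down-set $I_\alpha$ of it, and put $U_{\alpha+1}=\Ub(I_\alpha)\subseteq U_\alpha\setminus I_\alpha$. At limit stages take intersections. The process stops at some stage $\gamma$. We have $\gamma>0$, because $U_0\cap\dn x_n$ contains the large set $X_{n+1}\cap\up x_{n+1}$.

The set $T=\bigcup_{\alpha<\gamma}I_\alpha$ is the linear sum of the $I_\alpha$. It is therefore a tube with a cofinal rising chain. Also $T<\Ub(T)=U_\gamma$, so $J'=\dn T$ belongs to $\cJ_n$. Finally, each $y\in U_0\setminus U_\gamma$ lies in $U_\alpha\setminus U_{\alpha+1}$ for some $\alpha$, and $I_\alpha$ is a down-set of $U_\alpha$. By Observation~\ref{obs:like}, either $y\in I_\alpha$ or $y$ has $\kappa$ neighbours in $I_\alpha$.
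\end{proof}

\noindent\textbf{Step 4: compactness.}
Applying Claim~\ref{claim:greedy} to $\dn X_{n+2}$ shows that $\cJ_n\neq\varnothing$. The claim also provides a map $J\mapsto J'$ from $\cJ_{n+1}$ to $\cJ_n$. By Step 2 and K\"onig's lemma, there are $J_n\in\cJ_n$ for $n\geq n_0$ such that each $J_{n+1}$ is mapped to $J_n$. Put $V_n=\Ub(J_n)$, and let $T_n<V_n$ be the maximal tube of $V_{n+1}\setminus V_n$ given by the claim. The set $V_{n_0}$ has no falling chain, so it has a maximal tube $T'$ by Lemma~\ref{lem:qf}.

Since $x_n\in V_n$, the up-sets $V_n$ cover $Q$. Thus $V_{n_0}$ and the sets $V_{n+1}\setminus V_n$ partition $Q$, and their maximal tubes satisfy $T'>T_{n_0}>T_{n_0+1}>\cdots$. The union of these tubes is a maximal tube of $Q$, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for countable posets]
Take $\kappa=\omega$. A maximal tube of $P$ would have a spine by Theorem~\ref{thm:zaguia}, and this would be a spine of $P$ by Lemma~\ref{lem:absorb}. So $P$ has no maximal tube, and Proposition~\ref{prop:tube} gives (ii), and hence (i).
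\end{proof}

\section{Uncountable posets}\label{sec:uncountable}

Call a poset \emph{tame} if it is FAC and contains none of $\Sigma G$, $\Sigma R$ and their reverses. Tameness is preserved by reversal and by passing to subsets. By Proposition~\ref{prop:tube}, a tame poset has a maximal $\mu$-tube for every infinite cardinal $\mu$. We must show that it has a spine.

If $L$ is a down-set of a poset $D$, write $D\to L$ if $D\setminus L$ has a spine $C$ with $C>L$. Taking unions of spines shows that $\to$ is transitive, and that $D$ has a spine whenever $D\to L$ and $L$ has one. We prove the following two statements by induction on $\kappa$, the second for uncountable $\kappa$ only.
\begin{itemize}[leftmargin=3.5em]
\item[$(\mathrm S_\kappa)$] Every tame poset of size at most $\kappa$ has a spine.
\item[$(\mathrm C_\kappa)$] If $K$ is tame and $\kappa$-like and $x\in K$, then $K\to L$ for some down-set $L$ with $x\in L$ and $|L|<\kappa$.
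\end{itemize}
We have already proved $(\mathrm S_\omega)$.

\subsection{Two lemmas on down-sets}

The first lemma gives two ways to pass from a poset to a smaller down-set.

\begin{lemma}\label{lem:descent}
Let $\mu$ be an infinite cardinal for which $(\mathrm S_\mu)$ holds, and let $D$ be a tame poset of size $\mu$.
\begin{enumerate}
\item If $I$ is a $\mu$-like down-set of $D$, and $I\to L$ with $|L|<\mu$, then $D\to L$.
\item If $D$ has no $\mu$-like down-set, then it has a filter $F$ such that $D\to\Lb(F)$ and $|\Lb(F)|<\mu=|\dn y|$ for all $y\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $C>L$ be a spine of the $\mu$-tube $I\setminus L$. By Observation~\ref{obs:like} and Lemma~\ref{lem:absorb}, $C$ is a spine of $D\setminus(L\cup\Ub(I))$. Add to it a spine of $\Ub(I)$, which exists by $(\mathrm S_\mu)$.

For (ii), let $T$ be a maximal $\mu$-tube of $D$; maximality forces $|T|=\mu$. Put
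\[
L=\{t\in T:|T\cap\dn t|<\mu\}\qquad\text{and}\qquad T'=T\setminus L.
\]
For $t\in L$ we have $|T\setminus\up t|<\mu$. Any $y\leq t$ has $N(y)\cap T\subseteq T\setminus\up t$, so it lies in $T$, and hence in $L$. Thus $L$ is a down-set of $D$. It would be $\mu$-like if it had size $\mu$, so $|L|<\mu$.

For $t\in L$ and $t'\in T'$, the set $T\cap\dn t'$ is too big to lie in $T\setminus\up t$. Hence $L<T'$. Every element of $D\setminus T$ has $\mu$ neighbours in $T'$, so $(\mathrm S_\mu)$ and Lemma~\ref{lem:absorb} give $D\to L$.

For $t,t'\in T'$, the set $T'\cap\dn t$ has size $\mu$, so one of its elements is comparable with $t'$. Therefore $t$ and $t'$ have a common lower bound in $T'$, and $F=\up T'$ is a filter. Finally $\Lb(F)=L$, since $T'$ has no least element and every element of $D\setminus T$ has a neighbour in $T'$.
\end{proof}

The second lemma will let us restrict attention to finitely many choices of $I$ in part (i).

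\begin{lemma}\label{lem:basis}
Let $K$ be an FAC poset and $\nu$ an infinite cardinal. There is a finite family $\cI$ of $\nu$-like down-sets of $K$ such that, for every $y\in K$, if $\dn y$ contains a $\nu$-like down-set then it contains a member of $\cI$.
\end{lemma}

\begin{proof}
Otherwise we can recursively choose elements $y_n$ and $\nu$-like down-sets $I_n\subseteq\dn y_n$ such that $I_m\not\subseteq\dn y_n$ for $m<n$. Then $y_m\not\leq y_n$ for $m<n$, so by Ramsey's theorem we may assume that $y_0>y_1>\cdots$.

Recursively choose $z_n\in I_n$ outside $\dn y_{n+1}$ and outside $\dn z_m$ for all $m<n$. This is possible because $I_n\cap\dn y_{n+1}$ is a proper down-set of $I_n$, so that it and the sets $\dn z_m$ all have size less than $\nu$. For $m<n$ we also have $z_m\not\leq z_n$, because $z_n\leq y_{m+1}$. The $z_n$ thus form an infinite antichain, a contradiction.
\end{proof}

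\subsection{The inductive step}

Let $\kappa$ be uncountable. Assume $(\mathrm S_\mu)$ for all infinite $\mu<\kappa$ and $(\mathrm C_\mu)$ for all uncountable $\mu<\kappa$. As before, small means of size less than $\kappa$.

\begin{proposition}\label{prop:cut}
The statement $(\mathrm C_\kappa)$ holds.
\end{proposition}

\begin{proof}
Let $K$ be tame and $\kappa$-like, and let $x\in K$. For $y\in K$ put
\[
f(y)=|K\setminus\up y|\qquad\text{and}\qquad g(y)=|\dn y|.
\]
Both functions are order-preserving, and $g(y)\leq f(y)+1<\kappa$. If $y\not\leq z$ then $\dn z\subseteq K\setminus\up y$, and so
\begin{equation}\label{eq:fg}
f(y)<g(z)\implies y\leq z.
\end{equation}
When $\kappa$ is singular, Fact~\ref{fact:size} shows that $g$ is unbounded below $\kappa$.

\medskip\noindent\textbf{Case 1: $\kappa$ is regular.}
Each $N(y)$ is small and $\kappa$ is uncountable, so each component of $K$ is small. Let $L$ be the union of $\dn x$ and the component of $x$. Then $L$ is a small down-set, $L<K\setminus L$, and $K\setminus L$ is a linear sum of small tame posets. Hence $K\to L$.

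\medskip\noindent\textbf{Case 2: $\omega<\cf\kappa<\kappa$.}
Call an uncountable cardinal $\nu<\kappa$ \emph{good} if $\{y:f(y)<\nu\}$ has size $\nu$. There are arbitrarily large good cardinals below $\kappa$. Indeed, given an infinite $\lambda_0<\kappa$, recursively choose $y_n$ with $g(y_n)\geq\lambda_n$ and put $\lambda_{n+1}=f(y_n)^+$. Then $\nu=\sup_n\lambda_n$ is less than $\kappa$. The set $\{y:f(y)<\nu\}$ contains every $\dn y_n$, and has size at most $\nu$ by Fact~\ref{fact:size}, so $\nu$ is good.

Choose a continuous increasing sequence of cardinals $(\nu_\alpha:\alpha<\cf\kappa)$ with supremum $\kappa$, such that $\nu_0=0$, $\nu_1>f(x)$, and every $\nu_{\alpha+1}$ is good. Define
\[
E_\alpha=\{y:\nu_\alpha\leq g(y)<\nu_{\alpha+1}\}\qquad\text{and}\qquad K_\alpha=\{y\in E_\alpha:f(y)<\nu_{\alpha+1}\}.
\]
The sets $E_\alpha$ partition $K$, and \eqref{eq:fg} gives $K_\alpha<K_\beta$ for $\alpha<\beta$. By Fact~\ref{fact:size} and goodness, $|E_\alpha|=|K_\alpha|=\nu_{\alpha+1}$. In particular $K_\alpha$ is $\nu_{\alpha+1}$-like.

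An element $y\in E_\alpha\setminus K_\alpha$ is below no element of $K_\alpha$, since $f$ is order-preserving, and is above at most $g(y)$ of them. So it has $\nu_{\alpha+1}$ neighbours in $K_\alpha$. By induction and Lemma~\ref{lem:absorb}, $E_\alpha$ has a spine $C_\alpha\subseteq K_\alpha$.

The set $K_0$ is a down-set containing $x$. By $(\mathrm C_{\nu_1})$, it has a down-set $L\ni x$ with $|L|<\nu_1$ such that $K_0\setminus L$ has a spine $C>L$. By Lemma~\ref{lem:absorb}, $C$ is a spine of $E_0\setminus L$. Now $C\cup\bigcup_{\alpha>0}C_\alpha$ witnesses $K\to L$.

\medskip\noindent\textbf{Case 3: $\cf\kappa=\omega$.}

\begin{claim}\label{claim:finite}
For each $u\in K$ there are a cardinal $\nu<\kappa$ and a finite family $\cL$ of small down-sets containing $u$, such that every small down-set $D$ with $|D|>\nu$ satisfies $D\to L$ for some $L\in\cL$.
\end{claim}

\begin{proof}
For infinite $\nu<\kappa$, let $\cF_\nu$ be the family of filters $F$ of $K$ with $|\Lb(F)|<\nu\leq g(y)$ for all $y\in F$. It is an undominated family of ideals of $K^*$. If $\cF_\nu$ is infinite and $\nu>f(v)$, then Lemma~\ref{lem:grid} and \eqref{eq:fg} give a copy of $G^*$ or $R^*$ above $v$ and below some other element. If $\cF_\nu$ were infinite for arbitrarily large $\nu<\kappa$, repeating this would give $(\Sigma G)^*$ or $(\Sigma R)^*$. We may therefore fix an uncountable $\nu$ with $f(u)<\nu<\kappa$ such that $\cF_\nu$ and $\cF_{\nu^+}$ are finite.

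Let $\cI$ be given by Lemma~\ref{lem:basis} for this $\nu$. Each $I\in\cI$ is a down-set of size $\nu>f(u)$, so it contains $u$. Use $(\mathrm C_\nu)$ to fix $L_I\ni u$ with $I\to L_I$ and $|L_I|<\nu$. Put
\[
\cL=\{L_I:I\in\cI\}\cup\{\Lb(F):F\in\cF_\nu\cup\cF_{\nu^+}\}.
\]
By \eqref{eq:fg}, the sets $\Lb(F)$ here also contain $u$.

A filter of a down-set of $K$ generates a filter of $K$ with the same lower bounds. So Lemma~\ref{lem:descent} gives the following.
\begin{itemize}
\item[$(*)$] If a down-set $D$ of size $\nu$ contains a member of $\cI$, or contains no $\nu$-like down-set, then $D\to L$ for some $L\in\cL$.
\end{itemize}

We now prove the claim by induction on $\mu=|D|$, where $\nu<\mu<\kappa$. If $D$ has no $\mu$-like down-set, take $F$ from Lemma~\ref{lem:descent}(ii), so that $D\to\Lb(F)$. Either $|\Lb(F)|>\nu$ and the induction hypothesis applies to it, or $\up F\in\cF_{\nu^+}$ and $\Lb(F)\in\cL$.

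Suppose that $D$ has a $\mu$-like down-set $I$. For any $y\in I$, the statement $(\mathrm C_\mu)$ and Lemma~\ref{lem:descent}(i) give a down-set $D_y\subseteq I$ with $y\in D_y$, $|D_y|<\mu$ and $D\to D_y$. If some $y\in I$ has $g(y)>\nu$, apply the induction hypothesis to $D_y$.

Otherwise $\mu=\nu^+$ by Fact~\ref{fact:size}. Choose $Y\subseteq I$ of size $\nu$, taking $Y$ to be a $\nu$-like down-set if $I$ contains one. The union of the sets $I\setminus\up z$ for $z\in Y$ has size at most $\nu$, so $Y$ has an upper bound $y\in I$. Then $|D_y|=\nu$, and $(*)$ applies to $D_y$ by the choice of $Y$ and $\cI$.
\end{proof}

Choose $u_0=x,u_1,u_2,\dots$ recursively so that $\sup_n g(u_n)=\kappa$ and $g(u_{n+1})>\nu_n$, where $\nu_n$ and $\cL_n$ are given by Claim~\ref{claim:finite} for $u_n$. Each $\cL_n$ is non-empty, by the claim applied to $\dn u_{n+1}$. Each $D\in\cL_{n+1}$ has size greater than $\nu_n$, so $D\to L$ for some $L\in\cL_n$.

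K\"onig's lemma gives $L_n\in\cL_n$ with $L_{n+1}\to L_n$ for every $n$. By \eqref{eq:fg}, the sets $L_n$ cover $K$. The union of the spines witnessing $L_{n+1}\to L_n$ therefore witnesses $K\to L_0$.
\end{proof}

\begin{proposition}\label{prop:spine}
The statement $(\mathrm S_\kappa)$ holds.
\end{proposition}

\begin{proof}
Let $P$ be tame of size $\kappa$, and let $T$ be a maximal $\kappa$-tube of $P$. By Lemma~\ref{lem:absorb}, it suffices to find a spine in each component $K$ of $T$. We work inside $K$. By Fact~\ref{fact:path},
\begin{equation}\label{eq:between}
K\setminus(\dn y\cup\up z)\text{ is small for all }y,z\in K.
\end{equation}

Fix $x\in K$. We first find a down-set $K'\ni x$ such that $K\to K'$ and $K'\setminus\dn x$ is small. If $K\setminus\dn x$ is small, take $K'=K$. Otherwise $K\setminus\dn x$ is $\kappa$-like by \eqref{eq:between}, and it contains some $y>x$ because $N(x)$ is small. By $(\mathrm C_\kappa)$ we have $K\setminus\dn x\to L$ for some small $L\ni y$. The spine witnessing this lies above $y$, and hence above $\dn x$, so we may take $K'=L\cup\dn x$.

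As $K'\cap\up x$ is small, \eqref{eq:between} shows that $K'\setminus\dn y$ is small for every $y\in K'$. Thus the reverse of $K'$ is small or $\kappa$-like. In either case it has a spine, by $(\mathrm C_\kappa)$ and the induction hypothesis. Hence so does $K$.
\end{proof}

This completes the induction, and with it the proof of Theorem~\ref{thm:main}.

\section{Counterexamples}\label{sec:examples}

All our examples come from one construction, modelled on \cite{HolFalse}. Let $W$ be a well-founded FAC poset of pairs $(i,a)$, in which both the \emph{row} $i$ and the \emph{column} $a$ are order-preserving functions. Rows lie in $\NN\cup\{\infty\}$ and columns are ordinals. Order $\NN\times W$ by putting $(n,i,a)<(m,j,b)$ when one of the following holds:
\begin{itemize}[itemsep=0pt]
\item $n=m$ and $(i,a)<(j,b)$ in $W$;
\item $n=m+1$, and $i<j$ or $j=\infty$ or $a\leq b$;
\item $n\geq m+2$.
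\end{itemize}
The second condition is preserved when $(i,a)$ is decreased or $(j,b)$ is increased, so this is a partial order. Now replace each point $(n,i,a)$ by a non-empty chain, called a \emph{block} of \emph{level} $n$. An antichain meets at most two levels, so the resulting poset is FAC.

\subsection{An uncountable vacillating poset}

\begin{proof}[Proof of Theorem~\ref{thm:uncountable-example}]
Take $W=\omega\times\omega_1$ with the product order, and let every block be a copy of $\QQ$. Place a dense chain of size $\kappa$ above everything. Between any two comparable elements there is a third, so every saturated chain is dense. The poset is therefore vacillating.

Suppose that $C$ is a spine. Let $\pi$ send each element to the member of $C$ in its part, and note that $\pi$ is injective on chains. Write $C_n$ for the set of elements of $C$ in level $n$.

If $C_n$ is uncountable, then its columns are unbounded in some row $r_n$, and so it meets no higher row. If $C_n$ and $C_{n+1}$ are both uncountable, compare an element of $C_n$ with an element of $C_{n+1}$ in row $r_{n+1}$ and in a larger column. This gives $r_{n+1}<r_n$. Hence some $C_n$ is countable.

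Choose a row $i$, with $i>r_{n+1}$ if $C_{n+1}$ is uncountable, and take $x_\alpha$ in the block $(n,i,\alpha)$ for each $\alpha<\omega_1$. These elements form a chain, and $C_{n+1}$ is either countable or below all of them. So, for all but countably many $\alpha$, the element $\pi(x_\alpha)$ lies in level $n-1$; in particular $n\geq1$. Being incomparable with $x_\alpha$, it has column less than $\alpha$. By Fodor's pressing-down lemma, uncountably many of the $\pi(x_\alpha)$ have the same column. But each column of a level is countable, contradicting injectivity.
\end{proof}

\subsection{All four obstructions are needed}

In the countable examples, rapidly growing finite blocks replace Fodor's lemma. For pairs in $\{(i,a)\in\NN^2:i<a\}$, say that $(j,b)$ is \emph{lighter} than $(i,a)$ if $b<a$, or if $b=a$ and $j>i$. This orders the pairs in type $\omega$, so we may define
\[
s(i,a)=1+2\sum_{(j,b)\text{ lighter than }(i,a)}s(j,b).
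\]
Let $H_G$ and $H_R$ be obtained from $W=G$ and $W=R$ by giving the block $(n,i,a)$ size $s(i,a)$. Let $H^+$ be obtained from $W=G\cup(\{\infty\}\times\NN)$, with the product order, by using the same finite blocks and letting each block in row $\infty$ be a copy of $\QQ$.

In each of these three posets, let $M_n$ be the union of the finite blocks of level $n$. Let $Z$ be the union of the blocks in row $\infty$ over all levels; this is a chain, and is empty in $H_G$ and $H_R$. A chain $C$ is \emph{active} at $n$ if $C\cap M_n$ is infinite, and \emph{diagonal} at $n$ if $C\cap M_n$ meets infinitely many rows.

\begin{lemma}\label{lem:example}
The following hold in $H_G$, $H_R$ and $H^+$.
\begin{enumerate}
\item No chain is active at all sufficiently large $n$. A chain which is diagonal at $n+1$ misses $M_n$.
\item A chain which is diagonal at $n$ meets each row of $M_n$ in a finite set.
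\item Given a partition into antichains, each finite block $(n,i,a)$ has an element whose part is contained in the union of $Z$, the finite blocks $(n,j,b)$ with $(j,b)$ not lighter than $(i,a)$, and the finite blocks $(n+1,j,b)$ with $j\geq i$.
\end{enumerate}
\end{lemma}

\begin{proof}
An infinite chain in $M_n$ has unbounded columns, and its rows and columns are non-decreasing. So if it has infinitely many elements in one row, it meets no higher row, which gives (ii). It also follows that if $C$ is active at $n+1$, then every row met by $C\cap M_n$ exceeds every row met by $C\cap M_{n+1}$. This gives (i).

For (iii), the neighbours of the block in level $n-1$ lie in finite blocks with column less than $a$, and those in level $n+1$ have row at least $i$. The elements of the block lie in $s(i,a)$ different parts. Fewer than $s(i,a)$ elements lie in lighter blocks of levels $n$ and $n-1$, so one of these parts avoids them all.
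\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Suppose that $C$ is a spine of $H_G$ or $H_R$. We claim that if $C$ is not diagonal at $n+1$, then it is active but not diagonal at $n$.

Choose $i$ greater than every row met by $C\cap M_{n+1}$. By Lemma~\ref{lem:example}(iii), for every $a>i$ the chain $C$ meets a block $(n,j,b)$ such that $(j,b)$ is not lighter than $(i,a)$, and is equal to or incomparable with it. As $b\geq a$, the chain is active at $n$.

Suppose that it is diagonal at $n$. By Lemma~\ref{lem:example}(ii), we can choose $a>i$ so that $C\cap M_n$ meets row $a+1$, and all its elements in rows at most $i$ have column less than $a$. The corresponding pair $(j,b)$ then has $j>i$, and hence $b>a$. In $G$ this gives $(i,a)<(j,b)$, a contradiction. In $R$, incomparability with $(i,a)$ gives $j<a+1\leq b$. So $(j,b)$ is incomparable with all of row $a+1$, again a contradiction. This proves the claim.

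If $C$ were diagonal at some $n$, the claim would make it diagonal at $n+1$, contradicting Lemma~\ref{lem:example}(i). So $C$ is nowhere diagonal. By the claim it is then active at every $n$, which also contradicts Lemma~\ref{lem:example}(i). Thus $H_G$ and $H_R$ have no spine.

In both posets each set $\up x$ meets finitely many levels and is well-founded. So neither contains $(\Sigma G)^*$ or $(\Sigma R)^*$. If $H_G$ contained $\Sigma R$, then finitely many levels would contain a copy of $R$. By Ramsey's theorem for pairs, a single level would contain one. Similarly, if $H_R$ contained $\Sigma G$, then one of its levels would contain $G$.

An embedding of posets induces an embedding of their sets of non-principal ideals, ordered by inclusion, and replacing points by finite chains does not change these ordered sets. In both $G$ and $R$, the non-principal ideals are the whole poset and the ideals generated by single rows. For $G$ they form an infinite chain, and for $R$ they form an infinite antichain with a top element added. Neither embeds in the other. Hence $H_G$, $H_R$ and their reverses are the four required examples.
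\end{proof}

\subsection{Two or more chains}

\begin{proof}[Proof of Theorem~\ref{thm:k-example}]
We show that $H^+$ has the required properties.

\medskip\noindent\textbf{The poset is vacillating.}
Suppose that a saturated chain $C$ witnesses the contrary. Then $C$ contains no copy of $\QQ$. A saturated chain containing an element of $Z$ and one other element contains an interval of a rational block, so $C$ misses $Z$. Thus $C\cap\up x$ is well-ordered for every $x\in C$, and $C$ must be a decreasing sum of infinite well-ordered chains. It has no least element, so it meets infinitely many of the sets $M_n$. Fix $m$ with $C\cap M_m\neq\varnothing$.

The chain $C$ meets $M_n$ for every $n>m$, since otherwise the block $(n,\infty,0)$ could be inserted into it. By Lemma~\ref{lem:example}(i), $C\cap M_n$ is finite for some $n>m$. Let its greatest element lie in the block $(n,i,a)$, and let the least element of $C\cap M_{n-1}$ lie in the block $(n-1,j,b)$. These two elements are consecutive in $C$. If $a\leq b$, then the block $(n,\infty,a)$ lies between them. Otherwise $i<j$, and the block $(n,i,a+1)$ lies between them. Both cases contradict saturation.

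\medskip\noindent\textbf{There is no solution with $k\geq2$ chains.}
Suppose that there are disjoint chains $C_1,\dots,C_k$ and a partition as in the statement. Put $S=\bigcup_tC_t$. Any part not contained in $S$ meets all $k$ chains.

Suppose that $n\geq1$ and that some $C_t$ is inactive at $n$. The neighbours of the block $(n,\infty,a)$ are the elements of $M_n$ with column greater than $a$, and the elements of $M_{n-1}$ with column less than $a$. Only finitely many of these lie in $C_t$. As the block is an infinite chain, it must meet $S$. This holds for every $a$, so some chain $C_{t_n}$ meets infinitely many of the blocks $(n,\infty,a)$. The description of their neighbours shows that
\begin{equation}\label{eq:inactive}
C_{t_n}\text{ is inactive at both $n$ and $n-1$.}
\end{equation}
By Lemma~\ref{lem:example}(i), $C_1$ is inactive at arbitrarily large $n$. Downward induction therefore gives an index $t_n$ satisfying \eqref{eq:inactive} for every $n\geq1$.

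Now fix $n\geq0$. Choose $i$ greater than every row met by $C_t\cap M_m$, for all $t$ and $m\in\{n,n+1\}$ such that $C_t$ is not diagonal at $m$. By Lemma~\ref{lem:example}(ii), we can then choose $a>i$ so that, whenever $C_t$ is inactive or diagonal at $n$, all elements of $C_t\cap M_n$ in rows at most $i$ have column less than $a$.

The block $(n,i,a)$ misses $S$, so the part given by Lemma~\ref{lem:example}(iii) meets all $k$ chains. At most one of these $k$ elements lies in $Z$. Each of the others lies either in a block $(n,j,b)$ with $j<i$ and $b>a$, or in a finite block $(n+1,j,b)$ with $j\geq i$. So at least $k-1$ of the chains satisfy
\begin{equation}\label{eq:options}
\text{$C_t$ is active and not diagonal at $n$,\quad or\quad $C_t$ is diagonal at $n+1$.}
\end{equation}
By \eqref{eq:inactive} this fails for $t=t_{n+1}$, so it holds for all other $t$.

It follows from \eqref{eq:inactive}, \eqref{eq:options} and Lemma~\ref{lem:example}(i) that none of the chains is diagonal at $n$. Since $n$ was arbitrary, \eqref{eq:options} now says that every $C_t$ with $t\neq t_{n+1}$ is active at $n$. By \eqref{eq:inactive} this forces $t_n=t_{n+1}$ for all $n\geq1$. As $k\geq2$, there is $t\neq t_1$, and $C_t$ is active at every $n$. This contradicts Lemma~\ref{lem:example}(i).
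\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

Theorem~\ref{thm:main} gives a sufficient condition for a spine, and by Theorem~\ref{thm:sharp} each of its four exclusions is needed. It is not a characterisation. For instance, $\Sigma G$ has a spine, as do all of its subposets, since they are linear sums of tame posets. The counterexamples also depend on elements placed across the boundaries between consecutive summands.

\begin{question}
Is there a finite list of FAC posets without spines such that every countable FAC poset without a spine contains a member of the list?
\end{question}

Our positive results concern a single chain. Theorem~\ref{thm:k-example} shows that vacillation does not suffice for $k\geq2$ chains, but the example contains $\Sigma G$, so tameness might. We have not been able to decide this, even for countable posets of finite width. The step that does not transfer directly is Lemma~\ref{lem:open}: a convex set which accounts for one of the chains need not separate the problem for the others.

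\begin{question}
Let $P$ be tame and let $k\geq2$. Are there disjoint chains $C_1,\dots,C_k$ and a partition of $P$ into antichains such that each part $A$ meets $\min(|A|,k)$ of the chains?
\end{question}

\begin{thebibliography}{99}

\bibitem{AP}
U.~Abraham and M.~Pouzet, The chain covering number of a poset with no infinite antichains, \emph{C. R. Math.} 361 (2023), 1383--1399.

\bibitem{AK}
R.~Aharoni and V.~Korman, Greene--Kleitman's theorem for infinite posets, \emph{Order} 9 (1992), 245--253.

\bibitem{DG}
D.~Duffus and T.~Goddard, Some progress on the Aharoni--Korman conjecture, \emph{Discrete Math.} 250 (2002), 79--91.

\bibitem{DM}
B.~Dushnik and E.~W.~Miller, Partially ordered sets, \emph{Amer. J. Math.} 63 (1941), 600--610.

\bibitem{HolFalse}
L.~Hollom, The Aharoni--Korman conjecture is false, \emph{Israel J. Math.} (2026); arXiv:2411.16844.

\bibitem{HolStruct}
L.~Hollom, The structure of FAC posets and the Aharoni--Korman conjecture, arXiv:2607.02500 (2026).

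\bibitem{Lupini}
M.~Lupini, A countable scattered poset without a strongly maximal chain, preprint (2026), doi:10.5281/zenodo.23458450; cited as reported in \cite{HolStruct}.

\bibitem{Mirsky}
L.~Mirsky, A dual of Dilworth's decomposition theorem, \emph{Amer. Math. Monthly} 78 (1971), 876--877.

\bibitem{Rado}
R.~Rado, Partial well-ordering of sets of vectors, \emph{Mathematika} 1 (1954), 89--95.

\bibitem{Zaguia}
I.~Zaguia, Some progress on the Aharoni--Korman conjecture, \emph{Discrete Math.} 347 (2024), no.~10.

\end{thebibliography}

\end{document}
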